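\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Dfi}{Definition}[section]
\newtheorem{Rm}{Remark}[section]
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\def\ga{\gamma}
\def\vp{\varphi}
\def\ep{\varepsilon}
\def\Om{\Omega}
\def\om{\omega}
\def\ov{\overline}
\def\p{\partial}

\begin{document}

\title{Minmax Solutions to the Complex Monge-Amp\`ere Mean Field Equation and K\"ahler-Einstein Fillings of Large Volume}
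\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We set up a viscous Minmax scheme for the complex Monge-Amp\`ere mean field equation beyond the critical mass, where the free energy is unbounded from below. We use it to solve the equation, for almost every value of the parameter, on every strongly pseudoconvex domain with non trivial homology mod 2 and on every complex torus. In particular these domains carry K\"ahler-Einstein metrics with Einstein constant one, with potential vanishing at the boundary, and of almost every volume.}

\medskip

\noindent{\bf Math. Class. 32W20, 32Q20, 32U05, 58E05, 35J96}

\section{Introduction}

\subsection{The search for solutions beyond the critical mass.}

Liouville's equation for surfaces of constant curvature has kept reappearing since the XIXth century, in conformal geometry, in the statistical mechanics of vortices and in gauge theory. When the curvature is positive, the problem changes nature at a critical value of the total mass. Below that value there are ground states. Above it there are none, and existence becomes a question about the topology of the underlying space. This paper studies the same question in several complex variables.

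We write $dd^c:=\frac{i}{2\pi}\p\ov\p$, so that $(dd^c\log|z|^2)^n=\delta_0$ in $\C^n$, and we consider two settings.
\begin{itemize}
\item[(D)] $X=\ov\Om$, where $\Om\subset\C^n$ is a bounded, connected, strongly pseudoconvex domain with smooth boundary. $\cP$ is the set of plurisubharmonic (psh) functions which are continuous on $\ov\Om$, vanish on $\p\Om$, and for which $\MA(\vp):=(dd^c\vp)^n$ has finite mass.
\item[(C)] $(X,\om)$ is a closed connected K\"ahler manifold of dimension $n$ and $V:=\int_X\om^n$. $\cP$ is the set of continuous $\om$-psh functions with maximum $0$, and $\MA(\vp):=V^{-1}(\om+dd^c\vp)^n$.
\end{itemize}
Let $\mu$ be a smooth positive volume form of mass one on $X$ and let $\ga>0$. The {\it Monge-Amp\`ere mean field equation} is
\be
\label{MF}
\MA(\vp)=\frac{e^{-\ga\vp}\,\mu}{\int_Xe^{-\ga\vp}\,d\mu}\ ,\qquad\vp\in\cP .
\ee
In case (C) it is the equation of Aubin's continuity method \cite{Au}, and it prescribes $\mathrm{Ric}(\om')-\ga\,\om'$ for $\om'=\om+dd^c\vp$. In case (D), when $\mu$ is a multiple of the Lebesgue measure, it is the equation of the {\it K\"ahler-Einstein fillings} of Guedj, Kolev and Yeganefar \cite{GKY}.

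For $n=1$ the critical value in case (D) is $\ga=2$, which is the familiar mass $8\pi$. Ding, Jost, Li and Wang \cite{DJLW} went past it by a Minmax argument on domains with a hole and on surfaces of positive genus. All non critical masses were then reached by Chen and Lin \cite{CL} and, on arbitrary closed surfaces, by Djadli \cite{Dj}.

For $n\ge2$ the variational theory of (\ref{MF}) was built by Berman \cite{Be}, Berman and Berndtsson \cite{BB}, and in \cite{GKY}. Combined with the integrability theorem of \cite{ACKPZ}, it solves (\ref{MF}) in case (D) for $\ga<n+1$. In case (C) it applies up to a finite threshold, the analytic $\delta$-invariant (see \cite{Zh}). All these solutions are minimizers. The problem we address is whether (\ref{MF}) can be solved, for an arbitrary $\mu$, \underbar{above} these thresholds. To our knowledge no such result was available for $n\ge2$.

Two features of the one dimensional theory are lost in higher dimension. The potentials no longer fill a Hilbert space in which one could deform along a gradient. Moreover the ``improved'' Moser-Trudinger inequalities, which reveal the topology of the low energy levels, are proved by cutting off the potential, and this destroys plurisubharmonicity.

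\subsection{Free Energies.}

We take as unknown the square root of the density of $\MA(\vp)$. Let
\[
\cS:=\Big\{w\in W^{1,2}(X)\ ;\ \int_Xw^2\,d\mu=1\Big\},\qquad\cS^+:=\{w\in\cS\ ;\ w\ge0\},\qquad\nu_w:=w^2\mu .
\]
By Ko\l odziej's theorem there is a unique $\vp_w\in\cP$ with $\MA(\vp_w)=\nu_w$. The primitive of the operator $\MA$ is, in cases (D) and (C) respectively,
\[
E(\vp):=\frac1{n+1}\int_\Om\vp\,(dd^c\vp)^n,\qquad E(\vp):=\frac1{(n+1)V}\sum_{j=0}^n\int_X\vp\,(\om+dd^c\vp)^j\wedge\om^{n-j}.
\]
The entropy, the energy and the {\it free energy} of \cite{Be} are
\[
\Ent(w):=\int_Xw^2\log w^2\,d\mu,\qquad\cE(w):=E(\vp_w)-\int_X\vp_w\,d\nu_w,\qquad F_\ga:=\Ent-\ga\,\cE .
\]
On the round $S^2$ and at the critical $\ga$, the functional $F_\ga$ is the dual form of the Onofri energy.

\subsection{A Viscous Approximation of the Free Energy.}

The functional $F_\ga$ contains no derivative of $w$ and does not satisfy the Palais-Smale condition on $\cS$. We follow the scheme devised by Rivi\`ere \cite{Ri} for the Willmore energy. One adds a ``smoother'' multiplied by a small viscosity and performs the Minmax for the new functional. One then gains an extra bound from Struwe's monotonicity argument \cite{St}, and turns it into estimates which are independent of the viscosity. Our smoother is the Fisher information of $\nu_w$ :
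\[
F^\sigma_\ga(w):=F_\ga(w)+\sigma^2\int_X|\nabla w|^2\,d\mu .
\]
With this choice the Euler-Lagrange equation obeys a maximum principle. The parameter with respect to which we differentiate is $\ga$, as in \cite{DJLW}.

\begin{Dfi}
Let $P$ be a compact metric space and $f_0\in C^0(P,\cS^+)$. The associated {\bf admissible family} $\mathcal A$ is the set of continuous extensions of $f_0$ to the cone over $P$, with values in $\cS$. We denote
\[
\beta(\ga,\sigma):=\inf_{f\in\mathcal A}\ \max\ F^\sigma_\ga\circ f
\]
and we call $\mathcal A$ {\bf non trivial at} $\ga$ if $\beta(\ga,0)>\max_PF_\ga\circ f_0$. We allow $P=\emptyset$. The cone is then a point and non triviality means $\inf F_\ga>-\infty$.\hfill$\Box$
\end{Dfi}
The family $\mathcal A$ is never empty, since one can normalize $(1-t)f_0+t$.

\begin{Th}
\label{th-minmax}{\bf[Minmax Procedures for the Free Energy]}
Let $\Gamma$ be the set of $\ga>0$ at which some admissible family is non trivial. For every $\ga\in\Gamma$ outside a set of Lebesgue measure zero, (\ref{MF}) has a solution. In case (C) this solution is smooth. In case (D) it is smooth in $\Om$ and its Laplacian is bounded.\hfill$\Box$
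\end{Th}

Our main result is the following.

\begin{Th}
\label{th-domain}{\bf[Existence beyond the Critical Mass]}
In case (D) assume that $H_q(\Om,\Z_2)\ne0$ for some $q\ge1$. Then, for every $\mu$, equation (\ref{MF}) has a solution $\vp\in C^\infty(\Om)\cap C^1(\ov\Om)$ for almost every $\ga\in(0,+\infty)$.\hfill$\Box$
\end{Th}

Taking for $\mu$ the normalized Lebesgue measure and $u:=\ga\,\vp$ gives the next statement, in which $\mathrm{Ric}=-dd^c\log\det$.

\begin{Co}
{\bf[K\"ahler-Einstein Fillings of Almost Every Volume]}
Let $\Om$ be as in theorem~\ref{th-domain}. For almost every $v>0$ there is a smooth K\"ahler metric $dd^cu$ on $\Om$ such that
\[
\mathrm{Ric}(dd^cu)=dd^cu,\qquad u=0\ \mbox{ on }\p\Om,\qquad\int_\Om(dd^cu)^n=v .
\]
\hfill$\Box$
\end{Co}

\begin{Rm}
Minimization stops at $v=(n+1)^n$, the volume of $\C P^n$. Some assumption on $\Om$ is needed to go further : by Pohozaev's identity there is no solution on the unit disc for $v\ge2$. Ours is the assumption made by Bahri and Coron \cite{BC} for the critical Sobolev exponent. It holds for instance for $\{\sum_j(\log|z_j|)^2<1\}$ and for thin tubes around closed totally real submanifolds of positive dimension.\hfill$\Box$
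\end{Rm}

As in \cite{BC} and \cite{Dj}, the admissible families are modelled on spaces of barycenters. The new ingredient is lemma~\ref{lm-atom}, which replaces the improved Moser-Trudinger inequality.

On a closed manifold the measures $\nu_w$ can also concentrate along subvarieties, and we have no model for the low energy levels. We use instead a symmetry of $X$, which neither $\om$ nor $\mu$ is required to respect. Let $\ell(\vp,x)$ be the Lelong number, normalized by $\ell(\log|z|^2,0)=1$. For an automorphism $g$ of $X$ of finite order we set
\[
\tau_g:=\sup\Big\{\min_j\ \ell(\vp,g^j(x))\ ;\ x\in X,\ \vp\not\equiv-\infty\mbox{ is }\om\mbox{-psh}\Big\}.
\]

\begin{Th}
\label{th-closed}{\bf[Closed Manifolds]}
In case (C) let $g$ be a holomorphic automorphism of prime order which preserves the class of $\om$. Then, for every $\mu$, equation (\ref{MF}) has a smooth solution for almost every $\ga$ such that $\ga\,\tau_g<1$.\hfill$\Box$
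\end{Th}

\begin{Co}
\label{co-tori}{\bf[Complex Tori]}
Let $X$ be a complex torus. For every K\"ahler form $\om$ and every $\mu$, equation (\ref{MF}) has a smooth solution for almost every $\ga\in(0,+\infty)$.\hfill$\Box$
\end{Co}

\noindent{\bf Open Problem 1.} {\it The exceptional null sets above may depend on $\mu$, and we do not identify them. Is the one in theorem~\ref{th-domain} contained in $\{(n+1)\,k^{1/n}\ ;\ k=1,2,\dots\}$, as it is for $n=1$ ? This would follow from a mass quantization theorem for blowing-up solutions of (\ref{MF}).}

\medskip

\noindent{\bf Open Problem 2.} {\it Does corollary~\ref{co-tori} hold on $\C P^n$ for $n\ge2$ ?}

\section{The space of densities and their potentials.}

We collect here the known results that we need. The Bedford-Taylor comparison principle, and the weak continuity of $\MA$ under uniform convergence, are used freely (see \cite{GZ}).

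\begin{Th}
\label{th-pot}
The following holds in both cases (D) and (C).
\begin{itemize}
\item[i)] {\rm(\cite{Ko}, \cite{GKZ}, \cite{Ch}, \cite{DDG})} Let $p>1$. For every probability density $\rho\in L^p(\mu)$ there is a unique $\vp\in\cP$ with $\MA(\vp)=\rho\,\mu$. It is H\"older continuous on $X$, with exponent and norm controlled by $p$ and $\|\rho\|_{L^p}$.
\item[ii)] {\rm(\cite{BB}, \cite{GZ})} For $\vp,\psi\in\cP$ one has
\[
E(\psi)-E(\vp)\le\int_X(\psi-\vp)\,\MA(\vp),\qquad0\le-E(\vp)\le n\Big(E(\vp)-\int_X\vp\,\MA(\vp)\Big)+C .
\]
\item[iii)] {\rm(\cite{BB}, \cite{GKY}, \cite{BBEGZ})} For all $\alpha,M>0$, the integral $\int_Xe^{-\alpha\vp}d\mu$ is bounded on $\{\vp\in\cP\ ;\ E(\vp)\ge-M\}$.\hfill$\Box$
\end{itemize}
\end{Th}

For a ball $B\subset\C^n$, Cegrell's class $\cF(B)$ consists of the decreasing limits of bounded psh functions with zero boundary values and uniformly bounded Monge-Amp\`ere masses.

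\begin{Th}
\label{th-int}
\begin{itemize}
\item[i)] {\rm(\cite{Ce}, \cite{ACKPZ})} The operator $(dd^c\,\cdot)^n$ extends to $\cF(B)$ and is weakly continuous along decreasing sequences. The elements of mass at most one form a compact subset of $L^1_{loc}(B)$. If $u\in\cF(B)$ and $v$ is psh with $u\le v\le0$, then $v\in\cF(B)$ and, for every bounded psh function $h\le0$,
\[
\int_B(-h)\,(dd^cv)^n\le\int_B(-h)\,(dd^cu)^n .
\]
\item[ii)] {\rm(\cite{ACKPZ}, \cite{DP})} If $\psi\in\cF(B)$ and $\alpha^n\,(dd^c\psi)^n(\{x\})<n^n$, then $e^{-\alpha\psi}$ is integrable near $x$.
\item[iii)] {\rm(Skoda, see \cite{GZ})} If $\psi$ is psh and $\alpha\,\ell(\psi,x)<1$, then $e^{-\alpha\psi}$ is integrable near $x$.
\item[iv)] {\rm(\cite{DK})} Let $\psi_j\to\psi$ in $L^1_{loc}$ be psh functions. If $e^{-\alpha'\psi}$ is integrable near $x$ for some $\alpha'>\alpha>0$, then $e^{-\alpha\psi_j}\to e^{-\alpha\psi}$ in $L^1$ near $x$.\hfill$\Box$
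\end{itemize}
\end{Th}

We fix $p_0>1$ such that $W^{1,2}(X)$ embeds compactly in $L^{2p_0}$. By Ascoli's theorem and the uniqueness in theorem~\ref{th-pot} i),
\be
\label{cont}
w_j\rightharpoonup w\ \mbox{ weakly in }W^{1,2},\ w_j\in\cS\quad\Longrightarrow\quad\vp_{w_j}\to\vp_w\ \mbox{ uniformly.}
\ee

\section{Free Energies.}

Taking $\psi=0$ in theorem~\ref{th-pot} ii) gives $\cE\ge0$, so that $F^\sigma_\ga$ is non increasing in $\ga$. Jensen's inequality gives $\Ent\ge0$ and, more generally, for every bounded function $u$,
\be
\label{jensen}
\Ent(w)+\int_Xu\,d\nu_w\ge-\log\int_Xe^{-u}\,d\mu .
\ee

\subsection{The first variation.}

\begin{Lm}
\label{lm-var}
$F^\sigma_\ga$ is of class $C^1$ on the Hilbert manifold $\cS$ and, for $v\in T_w\cS$,
\[
dF^\sigma_\ga(w)\cdot v=2\sigma^2\int_X\nabla w\cdot\nabla v\,d\mu+2\int_XN(w)\,v\,d\mu,\qquad N(w):=w\,(\log w^2+\ga\,\vp_w).
\]
The map $N$ sends weakly convergent sequences of $\cS$ to strongly convergent sequences of $L^2$.\hfill$\Box$
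\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-var}.} The function $t\log t^2$ is continuous and is $O(1+|t|^{p_0})$. This settles the entropy term and, with (\ref{cont}), the last assertion. Applying theorem~\ref{th-pot} ii) to $\vp_w$ and $\vp_{\tilde w}$ in both orders gives
\[
-\int_X\vp_w\,(\tilde w^2-w^2)\,d\mu\le\cE(\tilde w)-\cE(w)\le-\int_X\vp_{\tilde w}\,(\tilde w^2-w^2)\,d\mu .
\]
By (\ref{cont}) the two extreme terms differ by $o(\|\tilde w-w\|_{W^{1,2}})$. Hence $d\cE(w)\cdot v=-2\int\vp_w\,w\,v\,d\mu$, which is continuous in $w$.\hfill$\Box$

\subsection{Low levels of the free energy in a domain.}

In case (D) we have
\be
\label{FD}
F_\ga(w)=\Ent(w)+\frac{n\,\ga}{n+1}\int_\Om\vp_w\,d\nu_w .
\ee

\begin{Lm}
\label{lm-atom}{\bf[Detection of a Heavy Ball]}
In case (D) let $m>0$ satisfy $\ga^nm<(n+1)^n$. For every $r>0$ there exists $L$ such that
\[
F_\ga(w)\le-L\quad\Longrightarrow\quad\nu_w(B_r(x))>m\ \mbox{ for some }x\in\ov\Om .
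\]
\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-atom}.} Assume that $F_\ga(w_j)\to-\infty$ while $\nu_{w_j}(B_r(x))\le m$ for all $j$ and all $x\in\ov\Om$. Let $B$ be an open ball of diameter $R>r$ containing $\ov\Om$. Extend $\nu_{w_j}$ by zero and let $\psi_j$ be its potential in $B$, given by theorem~\ref{th-pot} i). The comparison principle gives $\psi_j\le\vp_{w_j}$ on $\Om$. By theorem~\ref{th-int} i) we can assume that $\psi_j\to\psi\in\cF(B)$ in $L^1_{loc}(B)$.

The measures $\nu_{w_j}$ need not converge to $(dd^c\psi)^n$. We claim nevertheless that
\be
\label{atoms}
(dd^c\psi)^n(\{x\})\le m\qquad\forall\,x\in\ov\Om .
\ee
The upper regularizations $v_j:=(\sup_{l\ge j}\psi_l)^*$ are psh, satisfy $\psi_j\le v_j\le0$, and decrease to $\psi$. For $t>0$ let
\[
h(z):=\max\big\{t\log(|z-x|/R),\,-1\big\}.
\]
This function is psh and continuous, with $0\le-h\le1$ on $B$ and $h(x)=-1$. Outside $B_r(x)$ we have $-h\le t\log(R/r)$. Theorem~\ref{th-int} i) then gives
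\[
(dd^c\psi)^n(\{x\})\le\liminf_j\int_B(-h)\,(dd^cv_j)^n\le\liminf_j\int_B(-h)\,d\nu_{w_j}\le m+t\log\frac Rr .
\]
Letting $t\to0$ proves (\ref{atoms}).

Let $\alpha:=n\ga/(n+1)$. By assumption there is $\alpha'>\alpha$ with $(\alpha')^nm<n^n$. From (\ref{atoms}), theorem~\ref{th-int} ii) and iv), and the compactness of $\ov\Om$, we deduce that $\int_\Om e^{-\alpha\psi_j}d\mu$ is bounded. By (\ref{FD}) and (\ref{jensen}),
\[
F_\ga(w_j)\ge\Ent(w_j)+\alpha\int_\Om\psi_j\,d\nu_{w_j}\ge-\log\int_\Om e^{-\alpha\psi_j}\,d\mu\ge-C,
\]
which is a contradiction.\hfill$\Box$

\medskip

For a compact set $Y$ we denote by $\cB_k(Y)$ the space of probability measures on $Y$ carried by at most $k$ points, with the weak topology. Let $\eta_\ep$ be a standard radial mollifier supported in $B_\ep(0)$. For $Y\subset\Om$, $\ep$ small and $b\in\cB_k(Y)$, we define $f_\ep(b)\in\cS^+$ by
\be
\label{test}
\nu_{f_\ep(b)}:=(1-\ep)\ b*\eta_\ep+\ep\,\mu .
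\ee
The density of this measure is positive and depends continuously on $b$ in $C^1(\ov\Om)$. Hence $f_\ep$ is continuous.

\begin{Lm}
\label{lm-test}
If $\ga^n>k\,(n+1)^n$, then $\max_{\cB_k(Y)}F_\ga\circ f_\ep\to-\infty$ as $\ep\to0$.\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-test}.} Let $b=\sum_{i=1}^kt_i\,\delta_{x_i}$, $w=f_\ep(b)$ and $r_0:=\mathrm{dist}(Y,\p\Om)$. Since $w^2\le C\ep^{-2n}$, we have $\Ent(w)\le n\log\ep^{-2}+C$.

Let $u_i$ be the potential of $\delta_{x_i}*\eta_\ep$ in $B_{r_0}(x_i)$. It is radial and equals $\log(|z-x_i|^2/r_0^2)$ outside $B_\ep(x_i)$. Thus $u_i\le\log(\ep^2/r_0^2)$ on $B_\ep(x_i)$. The comparison principle gives $\vp_w\le((1-\ep)\,t_i)^{1/n}u_i$ on $B_{r_0}(x_i)$. Therefore
\[
-\int_\Om\vp_w\,d\nu_w\ge(1-\ep)^{1+\frac1n}\sum_{i=1}^kt_i^{1+\frac1n}\ \log\frac{r_0^2}{\ep^2}\ge k^{-\frac1n}\log\ep^{-2}-C .
\]
By (\ref{FD}) we obtain $F_\ga(w)\le n\big(1-\frac{\ga}{(n+1)\,k^{1/n}}\big)\log\ep^{-2}+C$, uniformly in $b$.\hfill$\Box$

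\subsection{Low levels of the free energy on a closed manifold.}

Let $g$ be as in theorem~\ref{th-closed} and let $G$ be the group it generates. The rule $\nu_{g\cdot w}=g_*\nu_w$ defines a continuous action of $G$ on $\cS^+$, since $g\cdot w$ is the product of $w\circ g^{-1}$ with a fixed smooth positive function.

\begin{Lm}
\label{lm-sym}
There is $C_0$ such that $|F_\ga(g^j\cdot w)-F_\ga(w)|\le C_0$ for all $j$ and $w$. If moreover $\ga\,\tau_g<1$, there exist $L$, a finite dimensional real representation $W$ of $G$ without non zero fixed vector, and a continuous equivariant map $\Theta:\cS^+\to W$ which does not vanish on $\{F_\ga\le-L\}$.\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-sym}.} Let $\ov\om=\om+dd^ch$ be the average of $\om$ over $G$ and let $\ov\mu:=V^{-1}\ov\om^{\,n}$. We denote with a bar the potential, the energy and the free energy of the measure $\nu_w$ computed with $(\ov\om,\ov\mu)$. Then $\ov\vp_w$ equals $\vp_w-h$ up to a constant bounded by $\|h\|_\infty$, and
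\[
\ov\cE(w)=\cE(w)+\int_Xh\,d\nu_w-E(h).
\]
The two entropies differ by at most $\|\log(\ov\mu/\mu)\|_\infty$. Hence $F_\ga-\ov F_\ga$ is bounded. Since $\ov F_\ga$ is $G$-invariant, the first assertion follows.

The probability measure
\[
\theta_w:=Z_w^{-1}\,e^{-\ga\ov\vp_w}\,\ov\mu,\qquad Z_w:=\int_Xe^{-\ga\ov\vp_w}\,d\ov\mu,
\]
depends continuously and equivariantly on $w$. We claim that, for $L$ large, the weak closure $M_L$ of $\{\theta_w\ ;\ F_\ga(w)\le-L\}$ contains no $G$-invariant measure.

Otherwise there are $w_j$ such that $F_\ga(w_j)\to-\infty$ and $\theta_{w_j}$ converges to an invariant probability measure $\theta$. Since $E\le0$ on $\cP$, (\ref{jensen}) gives $F_\ga(w)\ge-\log Z_w-C$. Thus $Z_{w_j}\to+\infty$. As $\max\ov\vp_{w_j}=0$, we can assume that $\ov\vp_{w_j}$ converges in $L^1$ to an $\ov\om$-psh function $\psi$. If $\ga\,\ell(\psi,x)<1$, theorem~\ref{th-int} iii) and iv) show that $e^{-\ga\ov\vp_{w_j}}$ is bounded in $L^1$ near $x$, so that $x\notin\mathrm{supp}\,\theta$. But the support of $\theta$ contains a whole orbit. This gives $\ga\,\tau_g\ge1$, and the claim is proved.

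Each $\theta\in M_L$ therefore has a non zero integral against some function $u-u\circ g$ with $u\in C^0(X)$. By compactness finitely many such functions are enough. Let $U$ be the span of their $G$-translates. Every element of $U$ has zero average over $G$, so neither $U$ nor $W:=U^*$ has a non zero fixed vector. We define $\Theta(w)\in W$ to be integration against $\theta_w$.\hfill$\Box$

\section{Uniform regularity for critical points of the viscous free energies.}

We return to the two cases (D) and (C).

\begin{Lm}
\label{lm-unif}{\bf[Estimates independent of $\sigma$]}
Let $\ga,M>0$. There exist $C>0$ and $a\in(0,1)$ with the following property. Let $\sigma>0$ and let $w\in\cS^+$ be a critical point of $F^\sigma_\ga$ on $\cS$ with $|F^\sigma_\ga(w)|+\cE(w)\le M$. Denote
\[
c:=F^\sigma_\ga(w)+\ga\,E(\vp_w),\qquad w_*:=e^{(c-\ga\vp_w)/2}.
\]
Then $|c|+\|\vp_w\|_{C^{0,a}(X)}\le C$ and, for every $h\in C^1(X)$,
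\be
\label{close}
\int_X|w-w_*|^2\,d\mu\le C\,\|w_*-h\|_\infty+C\,\sigma^2\int_X|\nabla h|^2\,d\mu .
\ee
\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-unif}.}

\noindent{\bf Step 1.} The equation. By lemma~\ref{lm-var} the Lagrange multiplier of the constraint is $\sigma^2\int|\nabla w|^2d\mu+\int N(w)\,w\,d\mu$, which equals $c$. Hence
\be
\label{EL}
\sigma^2\int_X\nabla w\cdot\nabla v\,d\mu+2\int_Xw\,\log\frac w{w_*}\ v\,d\mu=0\qquad\forall\,v\in W^{1,2}(X).
\ee
Theorem~\ref{th-pot} ii) bounds $E(\vp_w)$, and thus $c$. Since $\vp_w\le0$ we have $w_*\ge e^{c/2}$.

\medskip

\noindent{\bf Step 2.} The maximum principle. We claim that
\be
\label{mp}
\min_Xw_*\le w\le\max_Xw_* .
\ee
For $v=(w-\max w_*)^+$ both integrands in (\ref{EL}) are non negative, and the second is positive where $v>0$. Thus $v=0$. For $v=(\min w_*-w)^+$ both integrands are non positive, so both vanish. In particular $v$ is constant. If this constant were positive, $w$ would be constant, hence $w\equiv1<\min w_*$, and the second integrand would be negative. This proves (\ref{mp}).

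\medskip

\noindent{\bf Step 3.} The uniform bounds. Since $w$ is bounded we can take $v=w^3$, which gives $\int w^4\log(w/w_*)\,d\mu\le0$. The inequality $s\log s\ge s-1$ for $s=(w/w_*)^4$, followed by theorem~\ref{th-pot} iii), yields
\[
\int_Xw^4\,d\mu\le\int_Xw_*^4\,d\mu=e^{2c}\int_Xe^{-2\ga\vp_w}\,d\mu\le C .
\]
Theorem~\ref{th-pot} i) with $p=2$ now gives the H\"older bound on $\vp_w$. By (\ref{mp}), both $w$ and $w_*$ take their values in $[C^{-1},C]$.

\medskip

\noindent{\bf Step 4.} We take $v=w-h$ and use $\nabla w\cdot\nabla(w-h)\ge-\frac14|\nabla h|^2$. This gives
\[
2\int_Xw\,\log\frac w{w_*}\,(w-w_*)\,d\mu\le\frac{\sigma^2}4\int_X|\nabla h|^2\,d\mu+2\int_Xw\,\log\frac w{w_*}\,(h-w_*)\,d\mu .
\]
By step 3 the integrand on the left is at least $C^{-1}|w-w_*|^2$, and $w\log(w/w_*)$ is bounded. This proves (\ref{close}).\hfill$\Box$

\section{The Palais-Smale Condition and the Minmax procedure.}

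In this section $\sigma>0$ is \underbar{fixed}.

\subsection{The Palais-Smale Condition.}

\begin{Lm}
\label{lm-ps}
Any bounded sequence $w_j\in\cS$ with $\|dF^\sigma_\ga(w_j)\|\to0$ has a strongly convergent subsequence.\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-ps}.} We can assume that $w_j\rightharpoonup w$. Let $\lambda_j:=\int w_j(w_j-w)\,d\mu$, which tends to $0$. The vectors $v_j:=w_j-w-\lambda_jw_j\in T_{w_j}\cS$ are bounded in $W^{1,2}$ and tend to $0$ in $L^2$. Since $N(w_j)$ is bounded in $L^2$, the relation $dF^\sigma_\ga(w_j)\cdot v_j\to0$ gives $\int\nabla w_j\cdot\nabla(w_j-w)\,d\mu\to0$. Hence the convergence is strong.\hfill$\Box$

\subsection{Minmax critical points with controlled energy.}

\begin{Lm}
\label{lm-struwe}
Let $\mathcal A$ be an admissible family such that $\beta:=\beta(\ga,\sigma)>\max_PF^\sigma_\ga\circ f_0$. Assume that $\beta(\cdot,\sigma)$ is differentiable at $\ga$. Then $F^\sigma_\ga$ has a critical point $w\in\cS^+$ with
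\[
F^\sigma_\ga(w)=\beta\qquad\mbox{and}\qquad\cE(w)\le M:=|\p_\ga\beta(\ga,\sigma)|+2 .
\]
\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-struwe}.} We write $F$ for $F^\sigma_\ga$. The set
\[
A:=\{w\in\cS^+\ ;\ \cE(w)\le M,\ F(w)\le\beta+1\}
\]
is closed, and it is bounded because $\Ent\ge0$. Suppose that it contains no critical point at level $\beta$. By lemma~\ref{lm-ps} there is $0<\delta<\min\{1,\beta-\max_PF\circ f_0\}$ such that $\|dF\|\ge\delta$ on
\[
\mathcal U:=\{w\in\cS\ ;\ \mathrm{dist}(w,A)\le2\delta,\ |F(w)-\beta|\le\delta\}.
\]
Take a locally Lipschitz pseudo-gradient $\xi$ with $\|\xi\|\le1$ and $dF\cdot\xi\ge\delta/2$ on $\mathcal U$. Multiply it by a locally Lipschitz cut-off which vanishes outside $\mathcal U$ and equals one where $\mathrm{dist}(w,A)\le\delta$ and $|F-\beta|\le\delta/2$. Let $\Phi$ be the flow at time $\delta$ of the opposite of this field. Then $\Phi$ fixes $f_0(P)$ and does not increase $F$. A trajectory issued from $A$ stays within distance $\delta$ of $A$, so that
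\be
\label{push}
w\in A,\quad F(w)<\beta+\delta^2/2\quad\Longrightarrow\quad F(\Phi(w))<\beta .
\ee

For $s>0$ small we can choose $f\in\mathcal A$ with
\[
\max\,(F+s\,\cE)\circ f=\max F^\sigma_{\ga-s}\circ f\le\beta(\ga-s,\sigma)+s\le\beta+Ms .
\]
The map $w\mapsto|w|$ is continuous on $\cS$ and preserves all our functionals, so we can assume that $f\ge0$. We also take $Ms<\delta^2/2$. A point of the image of $f$ at which $F\ge\beta$ then satisfies $\cE\le M$ and $F<\beta+\delta^2/2$, so it belongs to $A$. By (\ref{push}) the map $\Phi\circ f\in\mathcal A$ satisfies $\max F\circ\Phi\circ f<\beta$. This is a contradiction.\hfill$\Box$

\section{The passage to the limit $\sigma\to0$.}

We combine the two parameters by means of Fatou's lemma, as Cheng and Zhou do in \cite{CZ}.

\medskip

\noindent{\bf Proof of theorem~\ref{th-minmax}.} Let $\mathcal A$ be non trivial at $\ga_0$. For $\ga\le\ga_0$ we have $\beta(\ga,\sigma)\ge\beta(\ga_0,0)$, whereas $\max_PF^\sigma_\ga\circ f_0$ is continuous in $(\ga,\sigma)$. Hence there are an interval $I(\ga_0)=(\ga_0-\ep,\ga_0)$ and $\sigma_0>0$ such that
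\[
\beta(\ga,\sigma)>\max_PF^\sigma_\ga\circ f_0\qquad\forall\,\ga\in I(\ga_0),\ \forall\,\sigma\le\sigma_0 .
\]
Let $\sigma_j\to0$ with $0<\sigma_j\le\sigma_0$. On $I(\ga_0)$ the functions $\beta(\cdot,\sigma_j)$ are non increasing and bounded from below by $\beta(\ga_0,0)$. Testing with one fixed element of $\mathcal A$ bounds them uniformly from above. By Fatou's lemma,
\[
\int_{I(\ga_0)}\liminf_j|\p_\ga\beta(\ga,\sigma_j)|\,d\ga<+\infty .
\]
For almost every $\ga\in I(\ga_0)$, lemma~\ref{lm-struwe} therefore provides, along a subsequence, critical points $w_j\in\cS^+$ of $F^{\sigma_j}_\ga$ for which $|F^{\sigma_j}_\ga(w_j)|+\cE(w_j)$ is bounded.

By lemma~\ref{lm-unif} we can assume that the corresponding constants $c_j$ converge to some $c$ and that $\vp_{w_j}\to\vp$ uniformly. Let $w_\infty:=e^{(c-\ga\vp)/2}$. For every $h\in C^1(X)$, (\ref{close}) gives
\[
\limsup_j\int_X|w_j-w_\infty|^2\,d\mu\le C\,\|w_\infty-h\|_\infty .
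\]
Since $w_\infty$ is continuous, it follows that $w_j\to w_\infty$ in $L^2$. Passing to the limit in $\MA(\vp_{w_j})=w_j^2\,\mu$, we find that $\MA(\vp)=e^{c-\ga\vp}\mu$ and that this measure has mass one. So $\vp$ is a H\"older continuous solution of (\ref{MF}).

In case (C), Sz\'ekelyhidi and Tosatti \cite{SzT} proved that bounded $\om$-psh solutions of $(\om+dd^c\vp)^n=e^{H(\vp,x)}\om^n$ are smooth whenever $H$ is smooth. In case (D) the regularity is lemma~\ref{lm-reg} of the appendix.

The union $I$ of the intervals $I(\ga_0)$, $\ga_0\in\Gamma$, is already the union of countably many of them. Hence (\ref{MF}) is solvable for almost every $\ga\in I$. The intervals attached to distinct points of $\Gamma\setminus I$ are disjoint, so $\Gamma\setminus I$ is countable. Theorem~\ref{th-minmax} is proved.\hfill$\Box$

\section{Non trivial admissible families.}

\subsection{Strongly pseudoconvex domains.}

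\noindent{\bf Proof of theorem~\ref{th-domain}.} A function with bounded Laplacian and zero boundary values is in $C^1(\ov\Om)$. By theorem~\ref{th-minmax} it is thus enough to prove that $\ga\in\Gamma$ whenever
\[
k\,(n+1)^n<\ga^n<(k+1)\,(n+1)^n\qquad\mbox{for some integer }k\ge0 .
\]
We apply lemma~\ref{lm-atom} with $m:=1/(k+1)$. For $k=0$ it says that $F_\ga$ is bounded from below, and we take $P=\emptyset$. From now on $k\ge1$.

\medskip

\noindent{\bf Step 1.} A projection onto barycenters. Let $Y\subset\Om$ be the complement in $\ov\Om$ of a collar of $\p\Om$, and let $\mathcal R:\ov\Om\to Y$ be the retraction along the collar. $Y$ is a compact triangulable space with the homology of $\Om$. By lemma~\ref{lm-bary}, $P:=\cB_k(Y)$ is a non contractible compact polyhedron. In particular there is a retraction $\pi$ onto $P$ from a neighbourhood of $P$ in the space of probability measures on $Y$.

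Let $\mathcal M_r$ be the set of probability measures on $\ov\Om$ carried by $k$ closed balls of radius $6r$ with centers in $\ov\Om$. Since $\mathcal R$ is uniformly continuous, we can fix $r$ so small that $\Pi:=\pi\circ\mathcal R_*$ is defined on $\mathcal M_r$. The map $\Pi$ is the identity on $P$. Let $L$ be given by lemma~\ref{lm-atom} for this $r$.

\medskip

\noindent{\bf Step 2.} Discarding the light part of a measure. Let $\chi$ be continuous, with $0\le\chi\le1$, $\chi=1$ on $B_{2r}(0)$ and $\chi=0$ outside $B_{3r}(0)$. For $w\in\cS$ with $F_\ga(w)\le-L$ we set
\[
\zeta_w(y):=\Big(\int_\Om\chi(z-y)\,d\nu_w(z)-\frac1{k+1}\Big)^+,\qquad\hat\nu_w:=\frac{\zeta_w\,\nu_w}{\int_\Om\zeta_w\,d\nu_w}.
\]
The function $\zeta_w$ is positive on the ball provided by lemma~\ref{lm-atom}, and this ball has positive mass. So $\hat\nu_w$ is well defined and depends continuously on $w$.

If $\zeta_w(y)>0$ then $\nu_w(B_{3r}(y))>1/(k+1)$. A maximal $6r$-separated subset of $\{\zeta_w>0\}\cap\ov\Om$ has therefore at most $k$ points, and $\hat\nu_w\in\mathcal M_r$. We obtain a continuous map
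\[
\Psi:\{F_\ga\le-L\}\longrightarrow P,\qquad\Psi(w):=\Pi(\hat\nu_w).
\]

\noindent{\bf Step 3.} By lemma~\ref{lm-test} we can fix $\ep<\min\{r,1/(k+1)\}$ such that $f_0:=f_\ep$ satisfies $\max_PF_\ga\circ f_0\le-L-1$. Let $b\in P$ and $w=f_0(b)$. If $y$ is at distance more than $4r$ from the support of $b$, then (\ref{test}) gives $\nu_w(B_{3r}(y))\le\ep$, and so $\zeta_w(y)=0$. Hence the segment joining $b$ to $\hat\nu_w$ lies in $\mathcal M_r$. Its image by $\Pi$ defines a homotopy from the identity of $P$ to $\Psi\circ f_0$.

If some extension $f$ of $f_0$ to the cone took its values in $\{F_\ga\le-L\}$, then $\Psi\circ f_0$ would be null homotopic and $P$ would be contractible. Thus $\beta(\ga,0)\ge-L$, and the family is non trivial at $\ga$.\hfill$\Box$

\subsection{Closed manifolds.}

The next argument is in the spirit of the perturbation from symmetry of Bahri and Berestycki \cite{BaB}.

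\medskip

\noindent{\bf Proof of theorem~\ref{th-closed}.} Let $\ga\,\tau_g<1$ and suppose that $\ga\notin\Gamma$. Then $\inf F_\ga=-\infty$. Moreover, after taking absolute values, every continuous map from a sphere to $\cS^+$ extends to a map from the ball to $\cS^+$ for which the maximum of $F_\ga$ is larger by at most one.

Let $C_0$, $L$, $W$ and $\Theta$ be given by lemma~\ref{lm-sym}. Choose an odd integer $d\ge\dim W$, a free linear action of $G$ on $S^d$, and an invariant cell decomposition. We build an equivariant map $f:S^d\to\cS^+$ skeleton by skeleton. One vertex of each orbit is sent to a point where $F_\ga\le-L-(d+1)(C_0+1)$. In each positive dimension we extend $f$ as above over one cell of each orbit. On the other cells $f$ is defined by equivariance.

Each of the $d+1$ stages raises the maximum of $F_\ga$ by at most $C_0+1$, so that $F_\ga\circ f\le-L$. For an invariant Euclidean norm, $\Theta\circ f/|\Theta\circ f|$ is then an equivariant map from $S^d$ to the unit sphere of $W$. This sphere has dimension less than $d$, and $G$ acts freely on it because its order is prime. The Borsuk-Ulam theorem for free actions \cite{Do} says that there is no such map. Hence $\ga\in\Gamma$, and theorem~\ref{th-minmax} concludes the proof.\hfill$\Box$

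\medskip

\noindent{\bf Proof of corollary~\ref{co-tori}.} It is enough to find translations $g$ of prime order with $\tau_g$ arbitrarily small. Since $\tau_g$ depends only on the class of $\om$, we compute it with the flat form $\om_0$ in this class.

Let $r>0$ be small. By Kronecker's theorem there is a point of $X$ of which finitely many multiples are $r/2$-dense. Points of prime order are dense in $X$, so some translation $g$ of prime order has $r$-dense orbits. Each orbit then contains at least $C^{-1}r^{-2n}$ points $x_i$ for which the balls $B_r(x_i)$ are disjoint. For any $\om_0$-psh function $\vp$, Lelong's monotonicity formula gives
\[
V=\int_X(\om_0+dd^c\vp)\wedge\om_0^{n-1}\ge C^{-1}\,r^{2n-2}\sum_i\ell(\vp,x_i).
\]
Hence $\tau_g\le C\,r^2$.\hfill$\Box$

\section{Appendix}

The first lemma goes back in substance to \cite{BC}. We include a short proof.

\begin{Lm}
\label{lm-bary}
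Let $Y$ be a compact polyhedron with $H_q(Y,\Z_2)\ne0$ for some $q\ge1$. For every $k\ge1$, $\cB_k(Y)$ is homeomorphic to a compact polyhedron and is not contractible.\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-bary}.} We realize $Y$ in a Euclidean space. A measure with at most $k$ atoms is determined by its moments of order less than $2k$. These moments identify $\cB_k(Y)$ with a compact semialgebraic set, which is triangulable. All the sets below are semialgebraic, and $H^{BM}$ denotes Borel-Moore homology. Coefficients are in $\Z_2$, and we take $q$ maximal.

Let $C_l\subset Y^l$ be the set of $l$-tuples of distinct points and let $D_l:=Y^l\setminus C_l$. We claim that
\be
\label{vanish}
H_j(D_l)=0\ \mbox{ for }j>(l-1)\,q\qquad\mbox{and}\qquad H^{BM}_j(C_l)=0\ \mbox{ for }j>l\,q .
\ee
We argue by induction on $l$. Filter $D_l$ by the number of distinct entries. The successive differences are disjoint unions of copies of the $C_i$ with $i<l$, and this gives the first assertion. The second follows from the exact sequence $H_j(Y^l)\to H_j^{BM}(C_l)\to H_{j-1}(D_l)$. In particular (\ref{vanish}) shows that $H_{kq}(Y^k)\to H^{BM}_{kq}(C_k)$ is injective.

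Let $Z\subset Y$ be a union of $q$-simplices which forms a non zero class in $H_q(Y)$. Let $T$ be the open $(k-1)$-simplex and $d:=kq+k-1$. By the K\"unneth formula and the injectivity above, $(Z^k\cap C_k)\times T$ is non zero in $H_d^{BM}(C_k\times T)$. Now $C_k\times T$ is a finite covering of $U:=\cB_k(Y)\setminus\cB_{k-1}(Y)$, and this cycle is the full preimage of $U\cap\cB_k(Z)$. Taking preimages under a finite covering is an injective chain map. Hence $U\cap\cB_k(Z)$ is a cycle, and it is non zero in $H^{BM}_d(U)$.

The boundary of the $d$-chain $\cB_k(Z)$ is thus carried by $\cB_{k-1}(Z)$, which has dimension $d-q-1<d-1$. So this boundary vanishes. The resulting class in $H_d(\cB_k(Y))$ is non zero, since its restriction to $U$ is non zero.\hfill$\Box$

\medskip

The second lemma uses the classical a priori estimates of \cite{CKNS}, with the dependence on the data made explicit, and the iteration considered in \cite{GKY}. Our solutions need not be stable under this iteration, so we have to count the number of steps.

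\begin{Lm}
\label{lm-reg}
In case (D) let $\vp\in\cP\cap C^{0,a}(\ov\Om)$, $a\in(0,1)$, be a solution of (\ref{MF}). Then $\Delta\vp\in L^\infty(\Om)$ and $\vp\in C^\infty(\Om)$.\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-reg}.} We write the equation as $\det(\vp_{j\ov k})=e^{H-\ga\vp}$ with $H\in C^\infty(\ov\Om)$, and we set $\Delta:=\sum_j\p_j\p_{\ov j}$. Let $\psi\in C^\infty(\ov\Om)$ with $\|\psi-\vp\|_\infty\le1$. By \cite{CKNS} there is a strictly psh function $v=\mathcal T\psi\in C^\infty(\ov\Om)$ such that
\[
\det(v_{j\ov k})=e^{G},\quad G:=H-\ga\psi,\qquad v=0\ \mbox{ on }\p\Om .
\]
Let $\Lambda:=1+\|\nabla\psi\|_\infty$. The constants below do not depend on $\psi$. Let $\varrho$ be a strictly psh defining function of $\Om$. Comparing $v$ with multiples of $\varrho$ and of $\vp$ gives
\be
\label{stab}
C\varrho\le v\le C^{-1}\varrho\qquad\mbox{and}\qquad\|\mathcal T\psi-\vp\|_\infty\le C_1\,\|\psi-\vp\|_\infty .
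\ee
After decreasing $a$, theorem~\ref{th-pot} i) gives $\|v\|_{C^{0,a}}\le C$.

\medskip

\noindent{\bf Step 1.} The gradient. Let $\mathcal L:=v^{j\ov k}\p_j\p_{\ov k}$ and $S:=\sum_jv^{j\ov j}$. The arithmetic-geometric inequality gives $S\ge C^{-1}$. For each real coordinate $t$ we have $\mathcal Lv_t=G_t$, so that $\mathcal L(\pm v_t+C\Lambda|z|^2)\ge0$. By (\ref{stab}), $|\nabla v|\le C$ on $\p\Om$. Hence $|\nabla v|\le C\Lambda$ on $\ov\Om$.

\medskip

\noindent{\bf Step 2.} The Laplacian at the boundary. Take unitary coordinates centered at a point of $\p\Om$, with $z_n=x+iy$ and with $\p_x$ the inner normal at $0$. Let $t$ be any real coordinate other than $x$ and let $D:=\p_t-(\varrho_t/\varrho_x)\,\p_x$. This field is defined on a fixed ball $B_\delta(0)$ and is tangent to $\p\Om$. Put $Q:=v^{j\ov k}v_{yj}v_{y\ov k}$. Since $\p_x=2\p_n+i\p_y$ and $v^{j\ov k}v_{n\ov k}=\delta_{jn}$, we have
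\[
|\mathcal L(Dv)|\le C\Lambda S+C\sqrt{SQ}\qquad\mbox{and}\qquad\mathcal L(v_y^2)\ge2Q-C\Lambda^2 .
\]
Thus $\mathcal L(\pm Dv+\Lambda^{-1}v_y^2)\ge-C\Lambda S$. On $\p\Om\cap B_\delta(0)$ we have $Dv=0$ and $|v_y|\le C|z|$. For constants $A_1\gg A_2\gg1$, the function
\[
\pm Dv+\Lambda^{-1}v_y^2-A_2\Lambda\,|z|^2+A_1\Lambda\,\varrho
\]
is therefore $\mathcal L$-subharmonic in $\Om\cap B_\delta(0)$, non positive on its boundary, and zero at $0$. Differentiating in $x$ at $0$ gives $|v_{tx}(0)|\le C\Lambda$.

The tangential second derivatives of $v$ at $0$ are those of $\varrho$ multiplied by $v_x(0)/\varrho_x(0)\in[C^{-1},C]$. Expanding the determinant then gives $v_{n\ov n}(0)\le C\Lambda^2$. So $\Delta v\le C\Lambda^2$ on $\p\Om$.

\medskip

\noindent{\bf Step 3.} A gain when $\psi$ is psh. Let $u:=\ga\psi+C|z|^2$, with $C$ so large that $\Delta G\ge-\Delta u$. Since $u$ is psh we have $\Delta u\le\Delta v\cdot\mathcal Lu$. The Aubin-Yau inequality $\mathcal L\log\Delta v\ge\Delta G/\Delta v$ (see \cite{GZ}) then gives $\mathcal L(\log\Delta v+u)\ge0$. By step 2,
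\be
\label{lap}
0\le\Delta v\le C\Lambda^2\qquad\mbox{on }\ov\Om .
\ee
Fix $s\in(1-a,1)$. Linear elliptic theory gives $\|v\|_{C^{1,s}(\ov\Om)}\le C\Lambda^2$. Interpolating with the $C^{0,a}$ bound, we obtain
\be
\label{gain}
1+\|\nabla\mathcal T\psi\|_\infty\le C\,(1+\|\nabla\psi\|_\infty)^\kappa,\qquad\kappa:=\frac{2(1-a)}{1+s-a}<1 .
\ee

\noindent{\bf Step 4.} The iteration. Extend $\vp$ by zero, let $\psi_0:=\vp*\eta_\ep$, and let $\psi_{l+1}:=\mathcal T\psi_l$. Then $\|\psi_0-\vp\|_\infty\le C\ep^a$. The functions $\psi_l$ are psh for $l\ge1$, and $\|\nabla\psi_1\|_\infty\le C/\ep$ by step 1. As long as the iterates stay within distance one of $\vp$, (\ref{stab}) and (\ref{gain}) give
\[
\|\psi_l-\vp\|_\infty\le C\,C_1^{\,l}\,\ep^a\qquad\mbox{and}\qquad\|\nabla\psi_{l+1}\|_\infty\le C\,\ep^{-\kappa^l}.
\]
Let $l$ be the first integer such that $\kappa^l\log\ep^{-1}\le1$. Then $C_1^{\,l}$ is bounded by a power of $\log\ep^{-1}$, so the iterates up to $\psi_{l+2}$ converge uniformly to $\vp$ as $\ep\to0$. Moreover $\|\nabla\psi_{l+1}\|_\infty\le C$, and (\ref{lap}) gives $0\le\Delta\psi_{l+2}\le C$. Hence $\Delta\vp\in L^\infty(\Om)$.

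By a theorem of Wang \cite{Wa}, a weak solution with bounded Laplacian of a complex Monge-Amp\`ere equation with positive H\"older continuous density is locally $C^{2,a'}$ for some $a'>0$. Schauder estimates then give $\vp\in C^\infty(\Om)$.\hfill$\Box$

\end{document}
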